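\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{}[section]
\def\d{\mbox{-}}
\def\c{\mbox{-}\cdots\mbox{-}}
\newcommand{\sm}{\setminus}
\newcommand{\cG}{\overline{G}}
\newcommand{\Proof}{\noindent{\bf Proof.}\ }
\newcommand{\bbox}{\hfill$\blacksquare$\medbreak}
\newcommand{\claim}[2]{\par\medskip\noindent(#1) {\em #2}\par\medskip}
\title{A shorter proof of the strong perfect graph theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
A graph is {\em Berge} if neither it nor its complement has an induced odd cycle of length at least five. Chudnovsky, Robertson, Seymour and Thomas proved that the Berge graphs are exactly the perfect graphs. We give a much shorter proof, quoting only results that predate theirs. It begins by showing directly that a suitably chosen smallest counterexample has no skew partition, balanced or not, and it ends by finding an even pair.
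\end{abstract}

\section{Introduction}

First, some terminology. Graphs are finite and simple, and we identify a set of vertices with the subgraph it induces. {\em Paths} are always induced, $P^*$ is the interior of a path $P$, and a {\em hole} is an induced cycle of length at least four. The prefix ``anti'' refers to the complement $\cG$; the vertices of an antipath or antihole are listed, and its length is measured, in $\cG$. Disjoint sets are {\em complete} to each other if all edges between them are present, and {\em anticomplete} if none are. We write $C(X)$ for the set of {\em $X$-complete} vertices, that is, those complete to $X$. We write $N(X)$ for the set of vertices outside $X$ with a neighbour in $X$, and call them the {\em attachments} of $X$. A graph is {\em Berge} if it has no odd hole or odd antihole, and {\em perfect} if $\chi=\omega$ for all its induced subgraphs. Our subject is the following, conjectured by Berge~\cite{Berge}.

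\begin{thm}\label{main}
A graph is perfect if and only if it is Berge.
\end{thm}

Chudnovsky, Robertson, Seymour and Thomas~\cite{CRST} deduced this from a decomposition theorem for Berge graphs, in a paper of 179 pages. Chudnovsky and Seymour~\cite{CS} later replaced its last 55 pages by a short argument with even pairs, building on work of Maffray and Trotignon~\cite{MT}. The combination is the simplest earlier proof known to us (see also~\cite{survey}).

We follow the plan of that proof, but we study only one smallest counterexample, and we do not reprove the decomposition theorem. Most of the saving has four sources.
\begin{itemize}
\item All skew partitions are excluded at the start (\ref{skew}). In \cite{CRST} this becomes available only after the hardest structural steps, and until then each skew partition must be shown to be balanced.
\item The theory of knots and striations, and with it the fifth basic class, is replaced by one short argument (\ref{knot}).
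\item For long odd prisms, one lemma about anticonnected sets (\ref{heavy}) and a closure operation on banisters replace the three kinds of ``breaker'' and the ``right-sequences''.
\item One lemma about holes with a single complete edge (\ref{cap}) drives both the exclusion of odd wheels and the search for an even pair.
\end{itemize}

Here is what we quote. A {\em cutset} is a set whose deletion leaves a disconnected graph. It is a {\em star cutset} if one of its vertices is adjacent to all the others, and a {\em skew cutset} if it is the union of two nonempty sets complete to each other. A {\em homogeneous pair} is a pair of disjoint nonempty sets $A,B$ with $|A\cup B|\ge3$, such that there are at least two other vertices, and each other vertex is complete or anticomplete to $A$, and to $B$. A {\em 2-join} is a partition $(V_1,V_2)$ of the vertices with $|V_1|,|V_2|\ge3$, with disjoint nonempty sets $A_i,B_i\subseteq V_i$, such that $A_1$ is complete to $A_2$, $B_1$ is complete to $B_2$, and no other edges join $V_1$ to $V_2$. An {\em even pair} is a pair of nonadjacent vertices joined by no odd path.

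\begin{thm}\label{known}
Let $G$ be imperfect, with all its proper induced subgraphs perfect. Then
\begin{itemize}
\item the same is true of $\cG$, and $|V(G)|=\alpha(G)\omega(G)+1$ {\rm\cite{Lovasz}};
\item $G$ has no star cutset {\rm\cite{Chvatal}}, no homogeneous pair {\rm\cite{CSb}} and no even pair {\rm\cite{Meyniel}};
\item $G$ has no 2-join, unless it is an odd hole {\rm(\cite{CC}; in this form, \cite{Corn})};
\item there are no two vertices such that every other vertex is adjacent to exactly one of them {\rm\cite{Olariu}}.
\end{itemize}
\end{thm}

We also use the fact that replacing a vertex of a perfect graph by a clique preserves perfection~\cite{Lovasz0}, K\H{o}nig's theorems on matchings and edge-colourings of bipartite graphs, and the Roussel--Rubio lemma \ref{RR}. Everything else is proved here.

A {\em prism} consists of triangles $\{a_1,a_2,a_3\}$ and $\{b_1,b_2,b_3\}$ and three disjoint paths $R_i$ from $a_i$ to $b_i$, its {\em rungs}, each of positive length, with no other edges. In a Berge graph the rungs have the same parity, and the prism is {\em even} or {\em odd} accordingly. It is {\em long} if some rung has length at least two. The next statement lists the steps of the proof; the remaining terms are defined where they are needed.

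\begin{thm}\label{steps}
If some Berge graph is imperfect, then there is one, $G$, with as few vertices as possible, such that in both $G$ and $\cG$:
\begin{enumerate}
\item every edge is in a triangle, and there is no skew cutset;
\item every appearance of a 3-connected graph is a degenerate appearance of $K_4$;
\item there is no long prism;
\item there is no appearance of $K_4$ and no double diamond;
\item there is no odd wheel;
\item there is an even pair.
\end{enumerate}
\end{thm}

\noindent{\bf Proof of \ref{main}, assuming \ref{steps}.} Odd holes and odd antiholes are imperfect, so perfect graphs are Berge. The converse holds because the last statement of \ref{steps} contradicts \ref{known}.\bbox

Section 2 collects parity lemmas. Step 1 is proved in section 3, step 2 in sections 4 and 5, step 3 in sections 6 and 7, and steps 4, 5 and 6 in sections 8, 9 and 10.

\section{Consequences of the Roussel--Rubio lemma}

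In this section $G$ is any Berge graph and $X$ is a nonempty anticonnected set. An {\em $X$-edge} is an edge with both ends in $C(X)$. An {\em $X$-gap} is a path of $G\sm X$ of length at least two whose ends are its only $X$-complete vertices. A hole disjoint from $X$ is {\em capped} by $X$ at $uv$ if $uv$ is an edge of it and $u,v$ are its only $X$-complete vertices. Roussel and Rubio~\cite{RR} proved:

\begin{thm}\label{RR}
Let $P$ be an odd $X$-gap. Either $P$ has length at least five and $X$ contains a {\em leap}, that is, vertices $x,x'$ such that $x\d P^*\d x'$ is a path; or $P$ has length three and its internal vertices are joined by an odd antipath with interior in $X$.
\end{thm}

When that antipath has length three, we call its interior a leap too.

\begin{thm}\label{parity}
Every $X$-complete vertex has a neighbour in the interior of every odd $X$-gap. Every hole disjoint from $X$ is capped by $X$ or has an even number of $X$-edges.
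\end{thm}
\Proof An $X$-complete vertex with no such neighbour would close the path or antipath of \ref{RR} to an odd hole or antihole. So in a hole with at least three $X$-complete vertices all gaps are even, and the second assertion follows.\bbox

We say $X$ is {\em linked} onto a triangle $\{a_1,a_2,a_3\}$ if there are disjoint paths $P_1,P_2,P_3$ in $G\sm X$, where $P_i$ has an end $a_i$ and meets $C(X)$, with no edges between them except those of the triangle.

\begin{thm}\label{link}
If $X$ is linked onto a triangle, then either two vertices of the triangle are $X$-complete, or one is and the other two are joined by an odd antipath with interior in $X$. In particular, a vertex linked onto a triangle has two neighbours in it.
\end{thm}
\Proof Suppose at most one $a_i$ is $X$-complete, and end each $P_i$ at its first $X$-complete vertex. We may assume that $P_1,P_2$ have the same parity, so $P_1\cup P_2$ is an odd gap. By \ref{parity}, $P_3=\{a_3\}$, and so $P_1,P_2$ have positive length. If both have length one we apply \ref{RR}. If, say, $P_1$ is longer, there is a leap, and its two vertices form holes with $a_3$ and subpaths of $P_1$ whose lengths differ by one, which is impossible.\bbox

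\begin{thm}\label{hat}
Let $Z$ be a hole of length at least six, capped by $X$ at $uv$. Then some vertex of $X$ has no neighbour in $Z\sm\{u,v\}$, or there are $x,x'\in X$ such that $x\d(Z\sm\{u,v\})\d x'$ is a path.
\end{thm}
\Proof Delete the edge $uv$ from $Z\cup X$. If the result is Berge, apply \ref{RR}. Otherwise it has an odd hole or antihole containing $u$ and $v$. Such a hole has exactly one vertex in $X$, giving the first outcome. In such an antihole $u,v$ are consecutive, and the two vertices next to them lie in $Z$ and make a 4-cycle with $u,v$, which is impossible.\bbox

\begin{thm}\label{evenanti}
Let $e\d q_1\c q_k\d f$ be an antipath with $k\ge3$ odd, and let $Q=\{q_1,\dots,q_k\}$. Let $Z$ be a path, or a hole of length at least six, disjoint from $Q$ and containing the edge $ef$. Suppose that by walking along $Z$ away from $ef$ in the two directions we reach two distinct $Q$-complete vertices. Then, after reversing the antipath if necessary, $Z$ contains a path $u\d f\d e\d c\d c'$ where $u,c'\in C(Q)$ and $q_k$ is the only nonneighbour of $c$ in $Q$. Moreover, every $Q$-complete neighbour of $e$ is adjacent to $c$ or $c'$, and $\cG$ contains a long prism.
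\end{thm}
\Proof Let $Q'=Q\sm\{q_1\}$ and $Q''=Q\sm\{q_k\}$. As there is no odd antihole, $Q'$-complete nonneighbours of $f$ and $Q''$-complete nonneighbours of $e$ are $Q$-complete. Let the two walks, stopped on reaching $C(Q)$, be $e\d c_1\c c_j$ and $f\d u_1\c u_i$. We use \ref{parity} with the vertex $u_i$. Applied to $Q'$ and $e\d c_1\c c_j$, it shows that $j$ is $1$ or even. So $c_1$ is $Q''$-complete, or else $f\d e\d c_1\c c_j$ is an odd $Q''$-gap; and $j\le2$, or else $c_1\c c_j$ is one. Similarly $u_1$ is $Q'$-complete and $i\le2$. If $i=j=2$ then $Q\cup\{c_1,u_1\}$ is an odd antihole, and if $i=j=1$ then $c_1\d e\d f\d u_1$ violates \ref{RR}. This gives the required path.

If $z\in C(Q)$ is adjacent to $e$ and to neither of $c,c'$, the gap $z\d e\d c\d c'$ and the vertex $u$ violate \ref{parity}. In $\cG$, the triangles $\{q_k,f,c\}$ and $\{e,c',u\}$ are joined by the rungs $q_k\c q_1\d e$, $f\d c'$ and $c\d u$.\bbox

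\section{Skew partitions}

Suppose that some Berge graph is imperfect. A {\em smallest counterexample} is one with as few vertices as possible; \ref{known} applies to it and to its complement.

\begin{thm}\label{flat}
There is a smallest counterexample $G$ such that in both $G$ and $\cG$ every edge is in a triangle.
\end{thm}
\Proof Choose $G$ to minimize the total number of edges of $G$ and of $\cG$ that are in no triangle. Suppose that $xy$ is such an edge, say of $G$, and delete it to obtain $G'$. An odd hole of $G'$ would be split by $xy$ into two induced cycles of $G$, one of them odd and hence a triangle. In a longer odd antihole of $G'$, the vertices $x,y$ would have a common neighbour. So $G'$ is Berge.

Let $\alpha=\alpha(G)$ and $\omega=\omega(G)$; then $\omega\ge3$, as $G$ is not bipartite. By \ref{known}, for each vertex $w$ the graph $G\sm w$ is the union of $\alpha$ cliques of size $\omega$, and these are cliques of $G'$. Hence $\alpha(G')\le\alpha$, and $G'$ cannot be coloured with $\omega$ colours. So $G'$ is a smallest counterexample. By \ref{known} some vertex is adjacent to neither of $x,y$, so the new edge of the complement is in a triangle. No triangle has been destroyed, and so $G'$ is a better choice than $G$.\bbox

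{\em From now on $G$ is as in \ref{flat}.} Whatever we prove about $G$ holds for $\cG$ too. Following \cite{CRST}, call a pair $(L,Y)$ of disjoint sets {\em balanced} if there is no odd path of length at least three with ends in $Y$ and interior in $L$, and no odd antipath of length at least three with ends in $L$ and interior in $Y$.

\begin{thm}\label{balanced}
Let $L,R,X,Y$ be nonempty sets partitioning $V(G)$, where $L$ is connected and anticomplete to $R$, and $Y$ is anticonnected and complete to $X$. Then $(L,Y)$ is not balanced.
\end{thm}
\Proof Take a counterexample with $Y$ minimal. Since neither $G$ nor $\cG$ has a star cutset, $|Y|,|L|,|R|\ge2$. Every $y\in Y$ has a neighbour in $L$; otherwise we could move $y$ to $R$, and all but one anticomponent of $Y\sm\{y\}$ to $X$. It follows that $(R,Y)$ is balanced. Indeed, an odd path through $R$ would make an odd hole with a path through $L$. An odd antipath of length three is also an odd path; and for a longer one, \ref{RR} in $\cG$ gives an odd antipath with the same interior and with ends in $L$.

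Let $\omega=\omega(G)$ and $s=\omega(Y)<\omega$. For $A\in\{L,R\}$, add to $A\cup X\cup Y$ a new vertex with neighbour set $Y$. The graph obtained is Berge, since $(A,Y)$ is balanced, and smaller than $G$, so it is perfect. Replace the new vertex by a clique of size $\omega-s$, and colour with $\omega$ colours. Exactly $s$ colours occur on $Y$, and none of them on $X$; let $A'$ be the set of vertices in $A$ with these colours. Then $Y\cup L'\cup R'$ has clique number $s$, and the rest of $G$ has clique number at most $\omega-s$. Both are perfect, so $G$ is $\omega$-colourable, a contradiction.\bbox

\begin{thm}\label{skew}
$G$ has no skew cutset.
\end{thm}
\Proof Suppose $B$ is one, with anticomponents $B_1,B_2,\dots$, and let $A=V(G)\sm B$ have components $A_1,A_2,\dots$. By \ref{balanced} no pair $(A_i,B_j)$ is balanced. So no vertex of $A$ is $B_j$-complete, for it would make $(A_i,B_j)$ balanced for each $A_i$ not containing it. By complementation, every vertex of $B$ has a neighbour in every $A_i$. Thus two nonadjacent vertices of $B$ are joined by paths through every $A_i$, and all these paths have the same parity. If they are odd, call the two vertices {\em partners}, and call the interior of each such path a {\em span}.

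\claim{1}{We may assume that every odd antipath of length at least three, with ends in $A$ and interior in $B$, has length three.}

If not, then (since we may take complements) there is an odd path $P$ with ends in $B$ and interior in $A_1$, and an odd antipath $x\d q_1\c q_k\d y$ with ends in $A$ and interior $Q\subseteq B_1$, both of length at least five. Using leaps in $G$ and in $\cG$, we may take the ends of $P$ in $B_2$, and $x,y$ in $A_2$. No vertex of $A_1$ is $Q$-complete, as it would close the antipath to an odd antihole. So $Q$ contains a leap $q_i,q_{i+1}$ for $P$, and since $k\ge4$ we may assume $i\ge2$. But then $P^*\cup\{q_i,q_{i+1},x\}$ is an odd hole. Thus (1) holds.

An antipath of length three is also a path, so every $A_i$ contains a span. By \ref{RR} and (1), for every span $P$, every $B_j$ contains partners joined by a path with interior $P$.

\claim{2}{If $P$ is a span and $z,z'$ are partners, then $z\d P\d z'$ is a path, for one of the two orientations of $P$.}

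Each vertex of $B$ is adjacent to two partners joined through $P$, and so has a neighbour in $P$. Hence some subpath of $P$ is a span joining $z$ to $z'$. Every vertex of $B$ has a neighbour in that span also, so it contains both ends of $P$. Thus (2) holds.

Let $E$ be the set of ends of spans, and $E'$ the set of vertices with a partner. Below, $F$ denotes a component of $A\sm E$, and $W$ an anticomponent of $B\sm E'$. Since $F$ contains no span and $W$ contains no partners, $(F,Y)$ is balanced for every $Y\subseteq B$, and $(L,W)$ is balanced for every $L\subseteq A$.

\claim{3}{$N(F)\cap E$ is complete to $N(F)\cap E'$, and $E\sm C(W)$ is anticomplete to $E'\sm C(W)$.}

Let $x\in E$ and $z\in E'$. If they are nonadjacent and in $N(F)$, then by (2) $x$ is adjacent to a partner $z'$ of $z$, and a path from $z$ to $z'$ through $F\cup\{x\}$ yields a span with an end in $F$, which is impossible. Suppose instead that they are adjacent and not $W$-complete. Let $x$ be an end of the span $P$, and take partners $u,v$ outside the anticomponent of $B$ that contains $W\cup\{z\}$. By (2), $u\d P\d v$ is an odd $(W\cup\{z\})$-gap. By \ref{RR} and (1), $W\cup\{z\}$ contains two partners, a contradiction. Thus (3) holds.

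\claim{4}{If some $F$ exists, then $N(F)\subseteq E$ and $B=E'$.}

First, every $W$ is complete to $E$. For suppose $x\in E\cap A_1$ is not $W$-complete, and let $L$ be the component of $G\sm(W\cup C(W))$ containing $x$. Every vertex of $B\sm(W\cup C(W))$ is in $E'$, so (3) implies that $L\subseteq A_1$. Now $L$, $Y=W$ and $X=C(W)\sm A_2$ contradict \ref{balanced}.

Consequently $Y_0=(N(F)\cap E')\cup(B\sm E')$ is complete to the nonempty set $N(F)\cap E$. If $Y_0\ne\emptyset$, then $L=F$ and an anticomponent $Y$ of $Y_0$ contradict \ref{balanced}, with $X=(N(F)\cap E)\cup(Y_0\sm Y)$. Thus (4) holds.

If $B\ne E'$, then $A=E$ by (4). By (2), internal vertices of spans are not in $E$, so all spans have length one. Then (1) holds in $\cG$ as well, with $E$ and $E'$ exchanged. So by passing to $\cG$ if necessary, we may assume that $B=E'$.

Now $A\sm E$ is anticomplete to $B$. Let $x,x'\in E$ be joined by a path with interior in $A\sm E$. If some $z\in B$ is adjacent to $x$ and not to $x'$, then its partner is adjacent to $x'$ and not to $x$; so the path is a span, and by (2) $x,x'$ have complementary neighbour sets in $B$. Since $A_1$ is connected, there is therefore a partition of $B$ into two nonempty sets such that the neighbour set in $B$ of each vertex of $E\cap A_1$ is one of them, and both occur. Thus either $(A_1,V(G)\sm A_1)$ is a 2-join, or $A_1$ is an edge in no triangle. Both are impossible.\bbox

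Since $\cG$ is connected, we deduce:

\begin{thm}\label{rest}
If $X$ is nonempty and anticonnected and $|C(X)|\ge2$, then $V(G)\sm(X\cup C(X))$ is nonempty and connected, and contains a neighbour of every vertex of $C(X)$.
\end{thm}

\section{Attachments to a line graph}

Let $\Gamma$ be a bipartite subdivision of a 3-connected graph $J$. The vertices of $J$ are the {\em branch-vertices} of $\Gamma$, the subdivided edges are its {\em branches}, and the two colour classes are its {\em sides}. A {\em track} is a path of $\Gamma$ in the usual sense, not necessarily induced. If deleting two vertices disconnects $\Gamma$, then they lie in one branch, and the part of the branch between them is one of exactly two components.

An {\em appearance} of $J$ is an induced subgraph $K$ of $G$ that is the line graph of such a graph $\Gamma$. We regard the vertices of $K$ as the edges of $\Gamma$, and write $\delta(c)$ for the set of edges at $c$. The edges of the branch from $u$ to $v$ form a path of $G$, the {\em rung} $R_{uv}$; it is even exactly when $u,v$ are on opposite sides. A subset of $K$ is {\em local} if it lies in a rung, or in $\delta(b)$ for a branch-vertex $b$. As $J$ is simple and $\Gamma$ has no triangle, every nonlocal set contains a nonlocal pair. A set {\em saturates} a branch-vertex $b$ if it misses at most one member of $\delta(b)$, and a vertex outside $K$ saturates $b$ if its neighbour set does. A vertex is {\em major} if it saturates every branch-vertex.

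A path $P$ outside $K$, with ends $f,f'$, {\em replaces} $R=R_{uv}$ if $f$ is complete to $\delta(u)\sm R$, and either
\begin{itemize}
\item $f'$ is complete to $\delta(v)\sm R$, or
\item $f'$ has a neighbour in $R\sm\delta(u)$, and no other vertex of $P$ does,
\end{itemize}
and there are no further edges between $P$ and $K\sm R$. We obtain a new appearance of $J$ by using, in place of $R$, the path $P$ (followed in the second case by the last part of $R$).

\begin{thm}\label{attach}
Let $K$ be an appearance of $J$, and let $F$ be a connected set disjoint from $K$, with no major vertex, whose attachments in $K$ are not local. Then $F$ contains a path $P$ that either replaces a rung, or is such that $K\cup P$ is the line graph of a bipartite graph obtained from $\Gamma$ by adding a track between two vertices not in a common branch. In the second case $K\cup P$ is an appearance of a graph with more edges than $J$.
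\end{thm}
\Proof We may take $F$ minimal, so it is a path $f_1\c f_n$. Let $X$ be its set of attachments in $K$. If $n\ge2$, let $X_1,X_2$ be those of $F\sm\{f_n\}$ and $F\sm\{f_1\}$; both are local. A {\em bridge} is a track of length at least two whose end-edges are its only edges in $X$, such that if $n=1$ it has length at least three, and if $n\ge2$ its end-edges are in $X_1\sm X_2$ and $X_2\sm X_1$. Every bridge forms a hole with $F$, so:

\claim{1}{All bridges have the same parity, and they are odd if $n=1$.}

\claim{2}{We may assume that one of the following holds.

{\rm(I)} For some rung $R=R_{uv}$ we have $X\subseteq R\cup\delta(u)\cup\delta(v)$, and if $n\ge2$ then each $X_i$ lies in one of these three sets.

{\rm(II)} For some $c_1,c_2$ not in a common branch we have $X\subseteq\delta(c_1)\cup\delta(c_2)$, and if $n\ge2$ then $X_i\subseteq\delta(c_i)$.}

First let $n=1$. Let $b$ be a branch-vertex that $X$ does not saturate, and let $T$ be the component containing $b$ after the edges in $X$ are deleted from $\Gamma$. Suppose that three disjoint edges $x_1,x_2,x_3\in X$ meet $T$, and take a minimal subtree $T_0$ of $T$ meeting all three. If each has only one end in $T_0$, two of these ends are on the same side, giving an even bridge. So we may assume that $T_0$ is a track from $x_1$ to $x_2$ through both ends $p,q$ of $x_3$. Its part $M$ between $p$ and $q$ is odd, of length at least three. Since $\Gamma\sm\{p,q\}$ is connected, it contains a track that starts in the interior of $M$, has no other vertex in $M$, and has its last edge and no other in $X$. Extending it along $M$ in either direction, and then by $x_3$, gives bridges of different parity.

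So by K\H{o}nig's theorem, two vertices $c_1,c_2$ cover all edges of $X$ that meet $T$. If they cover $X$ we are done. Otherwise $\Gamma\sm\{c_1,c_2\}$ has a component disjoint from $T$, and another contained in $T$. Then $c_1,c_2$ lie in one branch. Since $T$ contains two edges at $b$, the component disjoint from $T$ is the one inside that branch, and (I) holds.

Now let $n\ge2$, and suppose (I) fails. Then $X_1\cap X_2=\emptyset$, so $X_1,X_2$ are the neighbour sets of $f_1,f_n$. If neither contains two disjoint edges, (II) holds. Suppose $X_1$ does, and let $M$ be the least subtrack of a branch that contains $X_1$. A cycle through $M$ yields a hole through $f_1$, which shows that $M$ is odd. Shrink $M$ to one edge, and let this edge be $X_1$. Then $\Gamma$ stays bipartite, $X$ stays nonlocal, and (1) stays true. If (I) still fails, treat $X_2$ likewise. Now (II) holds, or (I) holds with the last shrunken edge outside $R$. The argument below uses only (1), and would show that the set $X_i$ consisting of this edge has at least two members. So in fact no shrinking occurs, and (2) holds.

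In case (II) let $\Gamma_0=\Gamma$. In case (I) let $c_1=u$, $c_2=v$, and obtain $\Gamma_0$ by deleting the edges and interior of the branch between them. Let $A_i$ be the set of edges of $\Gamma_0$ at $c_i$ that are in $X$.

\claim{3}{If there are disjoint edges $c_1p_1\in A_1$ and $c_2p_2\in A_2$, then $A_i$ contains all edges of $\Gamma_0$ at $c_i$, for $i=1,2$.}

As $\Gamma_0\sm\{c_1,c_2\}$ is connected, there is a bridge from $c_1$ to $c_2$. Suppose that $c_1q\notin A_1$ is an edge of $\Gamma_0$, and let $Z$ be the component of $\Gamma_0\sm\{c_1,c_2,p_1\}$ containing $q$. If an edge of $A_2$ has an end in $Z$, there is a bridge $p_1\d c_1\d q\c c_2$. If not, then since $\Gamma_0\sm\{c_1,p_1\}$ and $\Gamma_0\sm\{c_1,c_2\}$ are connected, both $c_2$ and $p_1$ have neighbours in $Z$, and there is a bridge $p_2\d c_2\c p_1\d c_1$ through $Z$. In either case (1) is violated. Thus (3) holds.

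In case (II), $X$ is not local, so (3) applies and gives the second outcome. In case (I) we may assume $A_1\ne\emptyset$. Suppose $A_2=\emptyset$. Then $X$ meets $R\sm\delta(u)$; let $x$ be its edge there nearest to $v$. Let $up\in A_1$. If some edge $uq$ of $\Gamma_0$ is not in $A_1$, then since $\Gamma_0\sm\{u\}$ and $\Gamma_0\sm\{u,p\}$ are connected, there are bridges $u\d p\c v\c x$ and $p\d u\d q\c v\c x$, contrary to (1). So $F$ replaces $R$.

Finally let $A_2\ne\emptyset$. If (3) applies then $F$ replaces $R$. Otherwise $A_1=\{uw\}$ and $A_2=\{vw\}$ for some branch-vertex $w$. As $X$ is not local it meets $R$; and as $u,v$ are on the same side, we may assume that the edge $x$ of $X\cap R$ nearest to $u$ is not in $\delta(v)$. Since $J\sm v$ and $J\sm w$ are 2-connected, there are bridges $v\d w\c u\c x$ and $w\d v\c u\c x$, contrary to (1).\bbox

Call a branch-vertex $b$ {\em active} for $P$ if some vertex of $P$ has two neighbours in $\delta(b)$. In the two kinds of replacement the active vertices are $u,v$, and $u$ alone, respectively; in the second outcome of \ref{attach} they are ends of the added track. (When $P$ is a single vertex that forms a new edge of $\Gamma$, the ends of that edge have no common neighbour.) Hence:

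\begin{thm}\label{two}
A vertex that is not major saturates at most two branch-vertices; and if it saturates both ends of a branch, it replaces the corresponding rung.
\end{thm}

\section{Line graphs}

We need a lemma on even prisms, which will be used again in the next section.

\begin{thm}\label{evenprism}
Let $Y$ be an anticonnected set disjoint from an even prism.
\begin{enumerate}
\item[(a)] If $C(Y)$ contains two vertices of one triangle and one of the other, then it contains two of each.
\item[(b)] If each vertex of $Y$ has two neighbours in each triangle, then $C(Y)$ contains two vertices of each triangle.
\end{enumerate}
\end{thm}
\Proof For (a), suppose that $a_3$ and two of the $b_i$ are $Y$-complete, and $a_1,a_2$ are not. If $i\in\{1,2\}$ and $b_i\in C(Y)$, then $R_i\sm\{b_i\}$ meets $C(Y)$; otherwise the odd gap $a_3\d R_i$ and another $Y$-complete $b_j$ violate \ref{parity}. We may assume $b_2\in C(Y)$. Then $Y$ is linked onto $\{a_1,a_2,a_3\}$, using $a_3$, $R_2\sm\{b_2\}$, and either $R_1\sm\{b_1\}$ or $R_1\d b_3$. By \ref{link} an odd antipath through $Y$ joins $a_1,a_2$, and $b_2$ closes it to an odd antihole.

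For (b), a minimal counterexample is the interior of an antipath, say $a_1\d y_1\c y_k\d a_2$, with $k\ge2$. Since (b) holds for $Y\sm\{y_1\}$ and $Y\sm\{y_k\}$, both $a_3$ and some $b_j$ are $Y$-complete, and so $k$ is odd. By (a), two of the $b_i$ are not $Y$-complete. Then one of them has $y_k$ as its only nonneighbour in $Y$, and it forms an odd antihole with $Y$ and $a_1$.\bbox

An appearance is {\em degenerate} if $\Gamma=K_{3,3}$, or if $J=K_4$ and the branch-vertices form a 4-cycle in $\Gamma$. Suppose, until \ref{lines} is proved, that there is an appearance other than a degenerate appearance of $K_4$. If $G$ or $\cG$ contains a nondegenerate appearance, choose one for which $J$ has as many edges as possible. We may assume it is in $G$, and we call the nondegenerate appearances of this $J$ in $G$ {\em good}. Otherwise let $J=K_{3,3}$, and call the copies of its line graph good. For a good appearance, the second outcome of \ref{attach} cannot occur.

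\begin{thm}\label{shadow}
If $R=R_{uv}$ is an even rung of positive length in a good appearance $K$, then no vertex saturates both $u$ and $v$.
\end{thm}
\Proof Suppose otherwise. Choose $K$, $R$ and a nonempty anticonnected set $Y$ of such vertices with $|Y|$ maximum, and let $X=C(Y)$. Since $J\sm u$ is 2-connected, any two members of $\delta(u)\sm R$ lie in a triangle of an even prism in $K$ with $R$ as a rung; and likewise at $v$. By \ref{evenprism}(b), $X$ saturates $u$ and $v$. Put
\[Z=X\cap(\delta(u)\cup\delta(v)),\qquad S=R\sm Z,\qquad T=K\sm(R\cup Z).\]
Then $S,T$ are nonempty, and no pair consisting of a vertex of $S$ and a vertex of $T$ is local. In particular $S$ is anticomplete to $T$. As $Y\cup(X\sm(S\cup T))$ is not a skew cutset, some path from $S$ to $T$ has nonempty interior $F$ disjoint from $K\cup X\cup Y$. Keeping $Y$ fixed, choose $K,R,F$ with $|F|$ minimum. By the choice of $Y$, no vertex of $F$ saturates both $u$ and $v$, so none is major. By \ref{attach}, a subpath $P$ of $F$ replaces a rung, giving an appearance $K'$. The $uv$-rung of $K'$ is again even and of positive length, so $K'$ is good.

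\claim{1}{In $K'$, the set $X$ saturates $u$ and $v$.}

By \ref{evenprism}(a) it is enough that $X$ saturates one of them. This is clear if $\delta(u)$ or $\delta(v)$ is unchanged. Otherwise $P$ is the new $uv$-rung. One end of $P$ is not the last vertex of $F$, and so has no neighbour in $T$; hence $X$ includes $\delta(u)\sm R$ or $\delta(v)\sm R$. Thus (1) holds.

Define $S',T'$ for $K'$ as before. Since $P\cap X=\emptyset$, either $P\subseteq S'$ and $T'=T$, or $P\subseteq T'$ and $S'=S$. In both cases a proper subset of $F$ is the interior of a path from $S'$ to $T'$, a contradiction.\bbox

In particular, a rung of positive length cannot be exchanged for a single vertex, and so exchanging a rung of a good appearance for another always gives a good appearance.

\begin{thm}\label{saturate}
If $K$ is good and $Y$ is an anticonnected set of major vertices, then $C(Y)$ saturates every branch-vertex.
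\end{thm}
\Proof Let $Y$ be a minimal counterexample. It is the interior of an antipath between two members of some $\delta(b)$, and so is an antipath $y_1\c y_k$, with $k\ge2$. By \ref{shadow}, every branch is a single edge or has both ends on the same side. Let $X=C(Y)\cap K$, and let $X_1$, $X_2$ be the sets of vertices of $K$ whose only nonneighbour in $Y$ is $y_1$, $y_k$ respectively. Call a branch-vertex {\em bad} if $X$ does not saturate it. By minimality, a bad vertex $b$ has exactly two edges outside $X$, one in $X_1$ and one in $X_2$. Thus every branch-vertex is incident with an edge of $X$. For bad $b$ we write $bp\in X_1$, $bq\in X_2$, and let $bs$ be an edge in $X$.

\claim{1}{$k$ is odd.}

Suppose $k$ is even, and $b$ is bad. As there is no odd antihole, every edge of $X$ meets $\{b,p,q\}$. Also no vertex $w$ has $wp,wq\in X$, since $bp\d Y\d bq\d wp\d bs\d wq$ would be an odd antihole. So every branch-vertex $w\notin\{b,p,q\}$ has exactly one edge in $X$, and is bad.

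Some edge of $X$ joins two bad vertices. To see this, take $w$ as above. If $wb\in X$ we are done, so say $wp\in X$. If $p$ is a branch-vertex, it is bad, by the previous paragraph applied to $w$. If it is not, then $p$ determines $w$. So if there is no such edge, $p$ and $q$ each account for at most one branch-vertex, and there are only three in all, which is impossible.

So let $b,w$ be bad with $bw\in X$, and let $wp',wq'\notin X$. Every edge of $X$ meets both $\{b,p,q\}$ and $\{w,p',q'\}$. Hence $X$ consists of $bw$ and a matching between $\{p,q\}$ and $\{p',q'\}$, and all branch-vertices are among these six, bad and of degree three. We may assume $pp'\in X$. If $qq'\notin X$, the branch-vertices form the 4-cycle $b\d p\d p'\d w$, and $K$ is not good. So $qq'\in X$. If $p$ is a branch-vertex then $qq'$ meets its edges outside $X$, so $p$ is adjacent to $q'$, and $q'$ is a branch-vertex. By symmetry, each of the pairs $\{p,q'\}$, $\{p',q\}$ consists of two adjacent branch-vertices or contains none. So again the branch-vertices form a 4-cycle, unless $\Gamma=K_{3,3}$. In that case $K$ is also a line graph of $K_{3,3}$ in $\cG$, with $X_1,X_2$ as disjoint triangles, and $K\cup Y$ is a nondegenerate appearance in $\cG$. This is contrary to the definition of ``good''. Thus (1) holds.

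As there is no odd antihole, every edge of $X_1$ meets every edge of $X_2$. Moreover, by \ref{link}:

\claim{2}{If $b$ is bad, there are no two disjoint tracks starting at $p$ and at $q$, both avoiding $b$ and $s$, and both containing an edge of $X$.}

\claim{3}{If $b$ is bad then $p,q$ are not both branch-vertices.}

Suppose they are. By (2) each has only one edge in $X$, and these edges have a common end $w$. So $p,q$ are bad and of degree three, and their remaining edges lie in $X_2$ and $X_1$, and meet at a vertex $b'$. If $b'$ or $w$ has degree two, then $b$ and the other of them separate $p,q$ from the rest of $J$; so $J=K_4$ and $K$ is degenerate, a contradiction. Thus both are branch-vertices. The same argument applied to $p$ shows that $b,b'$ have degree three and a common neighbour $s$, with $bs,b's\in X$. By 3-connectivity the rest of $\Gamma$ is a branch from $s$ to $w$, necessarily a single edge. So $\Gamma=K_{3,3}$. But then $(K\sm\{sw\})\cup Y$ is a nondegenerate appearance in $\cG$, with $Y$ as a rung, a contradiction. Thus (3) holds.

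Let $b$ be bad. We may assume that $p$ is internal to a branch from $b$ to $P$, say; so $b,P$ are on the same side. If $P$ were bad, its edges outside $X$ would be $Pp$ and $Pq$, and $q$ would violate (3). So $P$ has at least two edges in $X$.

Suppose that $q$ is also internal to a branch, from $b$ to $Q$ say. Since $J\sm b$ is 2-connected, there is a cycle through both branches that avoids $s$. It has length at least six, and has distinct edges of $X$ at $P$ and at $Q$. In the corresponding hole, the only neighbours of $bs$ are $bp$ and $bq$, contrary to \ref{evenanti}.

So $q$ is a branch-vertex. Suppose that $qw\in X$ with $w\ne P$. By (2), the branch from $b$ to $P$ has no edge in $X$, and the edges of $X$ at $P$ are $Pq$ and $Ps$. This holds for every choice of $s$, so $b$ and $P$ have degree three. Then $\{q,s\}$ separates them from the rest of $J$, and $K$ is a degenerate appearance of $K_4$, a contradiction. Hence $qP$ is the only edge of $X$ at $q$, and $q$ is bad. By (3) its third edge starts a branch to some $W$ on its own side, and the same argument with $b,q$ exchanged shows that $bW$ is the only edge of $X$ at $b$. Now $\{P,W\}$ separates $b,q$ from the rest of $J$, and once more $K$ is a degenerate appearance of $K_4$.\bbox

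\begin{thm}\label{nomajor}
No good appearance has a major vertex.
\end{thm}
\Proof Suppose otherwise. Choose a good $K$ and a nonempty anticonnected set $Y$ of major vertices with $|Y|$ maximum, and let $X=C(Y)$. No vertex outside $X\cup Y$ is major.

\claim{1}{If $K'$ is obtained by replacing a rung $R_{uv}$ by a path disjoint from $Y$, then every $y\in Y$ is major for $K'$.}

Suppose not. By \ref{two}, $J=K_4$, with other branch-vertices $w,x$, and $y$ replaces $R_{wx}$ in $K'$. So $w,x$ are on opposite sides, and $y$ has no neighbour in the new $uv$-rung $R'$. All even rungs of $K$ have length zero, by \ref{shadow}. Since $K$ is nondegenerate, we may therefore assume that $u,v,x$ are on one side, and $uw,vw$ are edges. As $y$ saturates $v$ in $K$, it is adjacent to the end $r$ of $R_{uv}$ in $\delta(v)$. Now $y$ is linked onto the triangle $\delta(u)$ of $K'$, using the edge $uw$, the rung $R_{ux}$, and a path to $r$ through $R'$ and the first edge of $R_{vx}$. But $uw$ is its only neighbour in that triangle, contrary to \ref{link}. Thus (1) holds.

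We may assume that $K\not\subseteq X$; for otherwise \ref{rest} and \ref{attach} give a path outside $X\cup Y$ that replaces a rung, and we apply (1). Take a rung $R=R_{uv}\not\subseteq X$. By \ref{saturate}, $X$ saturates $u$ and $v$. Define $S,T$ as in the proof of \ref{shadow}, and choose $K$, $R$ and $F$ with $|F|$ minimum as we did there. Again a subpath of $F$ replaces a rung. By (1) and \ref{saturate}, $X$ saturates $u,v$ in the new appearance, and the last paragraph of that proof gives a contradiction.\bbox

\begin{thm}\label{lines}
Every appearance in $G$ or in $\cG$ is a degenerate appearance of $K_4$.
\end{thm}
\Proof A {\em strip system} consists of disjoint sets $S_e$ ($e\in E(J)$) and sets $N_u\subseteq\bigcup_{e\ni u}S_e$ ($u\in V(J)$), such that
\begin{itemize}
\item every vertex of $S_{uv}$ is in a {\em $uv$-rung}, that is, a path in $S_{uv}$ that meets $N_u$ just in its first vertex and $N_v$ just in its last; and
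\item vertices in different sets $S_e$ are adjacent exactly when they lie in a common $N_u$.
\end{itemize}
A good appearance is a strip system; extend it to one with maximal union. Changing one rung at a time, we see that every choice of rungs forms a good appearance.

\claim{1}{If $F$ is connected and disjoint from the system, then its attachments in the system lie in one $S_e$ or one $N_u$.}

Let $F$ be a minimal counterexample. As before, two of its attachments already violate (1); choose rungs containing them, forming $K$. By \ref{attach}, \ref{nomajor} and minimality, $F$ is a path that replaces a rung $R=R_{uv}$, with $u$ active.

Obtain $K'$ from $K$ by changing the rung for one edge $e\ne uv$. The attachments outside this rung are unchanged. They include one in $\delta(u)\sm R$ and one in $(R\cup\delta(v))\sm\delta(u)$, and they are not local. So $F$ replaces a rung of $K'$. Suppose some $z\ne u,v$ is active in $K'$. It was not active in $K$, so $e$ is incident with $z$, and some unchanged attachment is an edge from $z$ to a vertex that was active, say $u$. Then $e$ is not incident with $u$, so $u$ is still active, and $F$ replaces $R_{zu}$. This is impossible, since $F$ has an unchanged attachment in $R\cup\delta(v)$ that is outside $\delta(u)\cup\delta(z)$. So only $u$ and $v$ can be active, and the unchanged attachments show that $F$ replaces $R$ in $K'$, in the same way as in $K$.

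By repeating this, the same is true for every choice of the rungs other than $R$. Hence we can add $F$ to $S_{uv}$, its first vertex to $N_u$, and (if $v$ is active) its last vertex to $N_v$. This contradicts maximality, and so (1) holds.

No $N_u$ is a skew cutset, so each component of the rest of $G$ attaches within one $S_e$. Let $V_1$ be the union of $S_{uv}$ and the components attached to it, and suppose $|V_1|\ge2$. If some $a$ lies in $N_u\cap N_v$, then $\{a\}\cup((N_u\cup N_v)\sm S_{uv})$ is a star cutset. Otherwise $(V_1,V(G)\sm V_1)$ is a 2-join, or $V_1$ is an edge in no triangle. Hence $|V_1|=1$ for every edge $uv$. So $G$ is the line graph of a bipartite graph, and is perfect by K\H{o}nig's theorem, a contradiction.\bbox

\section{Attachments to a prism}

A subset of a prism $K$ is {\em local} if it lies in a rung or in a triangle, and a vertex outside $K$ is {\em $K$-major} if it has at least two neighbours in each triangle.

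\begin{thm}\label{prism}
Let $F$ be a connected set disjoint from a prism $K$, with no $K$-major vertex, whose attachments in $K$ are not local. Then $F$ contains a path $f_1\c f_n$ whose edges to $K$ are, up to symmetry, one of the following:
\begin{enumerate}
\item[(a)] $f_1a_1,f_1a_2,f_nb_1,f_nb_2$, and either both or neither of $f_1a_3,f_nb_3$, where $n\ge2$;
\item[(b)] $f_1a_1,f_1a_2$, at least one edge from $f_n$ to $R_3\sm\{a_3\}$, and possibly edges to $a_3$;
\item[(c)] $f_1a_1,f_1b_1,f_na_2,f_nb_2$, where $n\ge2$ and $R_1,R_2$ have length one.
\end{enumerate}
\end{thm}
\Proof Let $A,B$ be the triangles. We may take $F$ minimal, so it is a path $f_1\c f_n$. If $n\ge2$, the sets $X_1,X_2$ of attachments of $F\sm\{f_n\}$ and $F\sm\{f_1\}$ are local. Up to symmetry there are four cases, and we use \ref{link} throughout.

First suppose that $n=1$ and $f_1$ has neighbours in all three rungs. We may assume it has at most one neighbour in $B$, so it is not linked onto $B$. Hence in two of the rungs its only neighbour is in $A$, and (b) holds.

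Second, suppose that the only edges from $F$ to $K$ join $f_1$ to $R_1$ and $f_n$ to $R_2$. If $f_1$ has just one neighbour $c$ in $R_1$, we may assume that $c\ne a_1$ and $f_n$ has a neighbour in $R_2\sm\{b_2\}$. Then $c$ is linked onto $A$, along $R_1$, through $F$ and $R_2$, and through $b_1$ and $R_3$; this is impossible. So $f_1$ has at least two neighbours in $R_1$, and similarly $f_n$ in $R_2$. If $f_1$ has two nonadjacent neighbours in $R_1$, it is linked in the same way onto both triangles, and is $K$-major. So $f_1,f_n$ each attach to the two ends of an edge, and $K\cup F$ is the line graph of a subdivision of $K_4$. This subdivision is bipartite, since $G$ is Berge and $f_1$ is not $K$-major. By \ref{lines} the appearance is degenerate, and (c) holds.

Third, let $n\ge2$, $X_1\subseteq A$ and $X_2\subseteq R_3$. We may assume $f_1$ is adjacent to $a_1$. It is adjacent to $a_2$, since otherwise $a_1$ is linked onto $B$, along $R_1$, along $R_2$, and through $F$ and $R_3$. So (b) holds.

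Finally let $n\ge2$, $X_1\subseteq A$ and $X_2\subseteq B$, with edges $f_1a_1$ and $f_nb_2$. If $F$ has the same parity as the rungs, then, as there is no odd hole, $f_1$ is adjacent to $a_i$ exactly when $f_n$ is adjacent to $b_i$; so (a) holds. Otherwise there is no $i$ for which both these edges are present. Since $F\d b_2\d b_3\d R_3\d a_3\d a_1$ is not an odd hole, one of $f_1a_3,f_nb_3$ is an edge, and (b) holds.\bbox

\begin{thm}\label{evenmajor}
If $K$ is an even prism, no vertex is $K$-major.
\end{thm}
\Proof Suppose otherwise. Choose an even prism $K$ and a nonempty anticonnected set $Y$ of $K$-major vertices, with as few $Y$-complete vertices in the triangles as possible, and then with $|Y|$ maximum. By \ref{evenprism}(b) we may assume $a_3,b_3\in C(Y)$. As $Y\cup(C(Y)\sm K)\cup\{a_3,b_3\}$ is not a skew cutset, some path from $R_3^*$ to $R_1\cup R_2$ has interior $F$ disjoint from $K\cup Y\cup C(Y)$. Subject to the earlier choices, take $|F|$ minimum.

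No vertex of $F$ is $K$-major, and only the last has neighbours in $R_1\cup R_2$. So \ref{prism} gives a subpath of type (b), which replaces one end of a rung. By \ref{evenprism}(a), the vertices of $Y$ are major for the new prism. If the rung replaced is $R_3$, there are now fewer $Y$-complete vertices in the triangles. Otherwise the subpath is the last vertex of $F$, and the rest of $F$ is a better choice for the new prism.\bbox

\section{Staircases}

Let $A,C,B$ be disjoint sets with nonempty union $S$. A {\em rung} of $S$ is a path from $A$ to $B$ with interior in $C$. A {\em step} is a pair of disjoint rungs $R_1,R_2$, where $R_i$ has ends $a_i\in A$ and $b_i\in B$, with no edges between them except $a_1a_2$ and $b_1b_2$, which are present. We say $S$ is {\em step-connected} if each of its vertices is in a step, and for every partition of $A$ or of $B$ into two nonempty sets, some step meets both. Then $A\cup C$ and $B\cup C$ are connected, and every vertex of $A$ has a nonneighbour in $B$, and vice versa.

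A vertex outside $S$ is a {\em left-star} if it is complete to $A$ and anticomplete to $B\cup C$, and a {\em right-star} if it is complete to $B$ and anticomplete to $A\cup C$. A {\em banister} is a path outside $S$ from a left-star to a right-star whose interior is anticomplete to $S$. It is {\em long} if it has length at least two. A {\em staircase} is a step-connected $S$ that has a long banister. A step and a banister form a prism, so all rungs and banisters have the same parity, which we call the parity of $S$.

Suppose, until \ref{nolong} is proved, that $G$ or $\cG$ contains a long prism, and hence a staircase. Choose a staircase $S$ in $G$ or $\cG$, even if possible, and subject to that with $|S|$ maximum. We may assume it is in $G$. Throughout, $R_0$ is an arbitrary long banister, from $a_0$ to $b_0$, and each statement may also be used with left and right exchanged.

\begin{thm}\label{grow}
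Let $K$ be the prism formed by $R_0$ and a step $R_1,R_2$. Let $F$ be connected and disjoint from $S\cup R_0$, with no $K$-major vertex, and with nonlocal attachments in $K$. Then the path given by \ref{prism} either has attachments exactly $a_1,a_2,b_1,b_2$, or is of type (b) with $R_0$ as the third rung. In particular, $F$ has attachments in both $R_1$ and $R_2$.
\end{thm}
\Proof Type (c) cannot involve $R_0$. In each remaining case the path, followed in type (b) by part of $R_1$ or $R_2$, is a new rung that forms a step with $R_1$ or $R_2$. We can add it to $S$, and $R_0$ is still a banister. This contradicts the choice of $S$.\bbox

A vertex outside $S$ {\em crosses} a step if it has neighbours in both rungs, and its neighbour set in the step is not $\{a_1,a_2\}$ or $\{b_1,b_2\}$. In this section a vertex is {\em major} if it crosses some step.

\begin{thm}\label{cross}
With $K$ as above, a vertex outside $S$ crosses $R_1,R_2$ if and only if it is $K$-major. If there is a major vertex then $S$ is odd. Every major vertex has neighbours in $A$ and in $B$, and is complete to $A$ or adjacent to $a_0$.
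\end{thm}
\Proof A vertex that crosses the step is $K$-major by \ref{grow}, and then $S$ is odd by \ref{evenmajor}. If $v$ is $K$-major and does not cross, then $S$ is odd and we may assume $v$ is adjacent to $a_0,a_1,b_0,b_1$ and anticomplete to $R_2$; but then $v\d a_0\d R_2\d b_1$ is an odd hole.

Let $v$ be major and nonadjacent to $a_0$. It has a neighbour in $R_0$; for otherwise it is adjacent to both ends of an odd path $a_1\d R_0\d b_2$ and to nothing else on it. If $v$ is not complete to $A$, choose a step with $v$ adjacent to $a_1$ and not to $a_2$. Then $v$ is not $K$-major, so does not cross, and has no neighbour in $R_2$. Its attachments in $K$ are not local, contrary to \ref{grow}.\bbox

\begin{thm}\label{path}
Let $P$ be a path outside $S$, with no major vertex, from a left-star to a vertex with a neighbour in $B\cup C$. Then $P$ contains a banister.
\end{thm}
\Proof Let $f_1\c f_k$ be a shortest counterexample to this or to its mirror image. Then $f_1$ is its only left-star, and only $f_k$ has a neighbour in $B\cup C$. Also $f_k$ is not a right-star, since then the path would be a banister or contain a shorter counterexample. As $f_k$ crosses no step, it is not complete to $B$. So there is a step such that $f_k$ has a neighbour in $R_1\sm\{a_1\}$ and is nonadjacent to $b_2$, and therefore has no neighbour in $R_2$.

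Choose $i<k$ maximum such that $f_i$ is in $R_0$ or adjacent to $a_2$, and let $F=\{f_{i+1},\dots,f_k\}$. By \ref{grow}, the attachments of $F$ in $R_0\cup R_1\cup R_2$ are local, so they lie in $R_1$ or in $\{b_0,b_1\}$. Hence $f_i\notin R_0$. Apply \ref{grow} to $F\cup\{f_i\}$, of which $b_2$ is not an attachment. It gives a path $f_i\c f_j$ with $j<k$ that extends along $R_0$ to a path $R$ ending at $b_0$, where $R,R_1,R_2$ form a prism. In this prism the attachments of $\{f_{j+1},\dots,f_k\}$ are not local, and none is in $R_2$. Whether this set contains a major vertex for the prism or a path as in \ref{prism}, both $a_1$ and $b_0$ are attachments of $F$, a contradiction.\bbox

The next three results deal with major vertices, so in them $S$ is odd.

\begin{thm}\label{three}
Let $Y$ be an anticonnected set disjoint from $S\cup R_0$.
\begin{enumerate}
\item[(a)] If $a\in A$ and $b\in B$ are nonadjacent and $Y$-complete, then $a\d R_0\d b$ has a $Y$-edge.
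\item[(b)] If $a_0,b_0\in C(Y)$ and every vertex of $Y$ has a neighbour in $B$, then $R_0^*$ meets $C(Y)$.
\end{enumerate}
Also:
\begin{enumerate}
\item[(c)] Let $q_1\c q_k$ be an antipath from a left-star to a right-star, with $k\ge3$ and with interior complete to $A\cup B$. There are no vertices $e,e'$ outside it whose only nonneighbours in it are $q_k,q_1$ respectively, such that either $e,e'$ are a nonadjacent right-star and left-star, or $e,e'$ are adjacent and anticomplete to $S$.
\end{enumerate}
\end{thm}
\Proof If (a) fails then, by \ref{parity}, the whole path is a gap, and there is a leap $y,y'$ with $y$ adjacent to $a_0$. Adding $y$ to $A$ and $y'$ to $B$ gives a larger staircase, with the new step $y\d b$, $a\d y'$.

If (b) fails, $R_0$ is an odd gap. The vertices of a leap would be joined by an odd path through $R_0^*$, and by a path through $B\cup C$ which is even because of $a_0$; these form an odd hole. So \ref{RR} gives an odd antipath with ends in $R_0^*$. In $\cG$ it is an odd $(B\cup C)$-gap, and $a_0$ violates \ref{parity}.

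For (c), take nonadjacent $a\in A$ and $b\in B$; the antihole $b\d q_1\c q_k\d a$ shows that $k$ is even. If a step had a rung of length at least three, then by \ref{parity} (using an end of the other rung) some internal vertex of it would be complete to $\{q_2,\dots,q_{k-1}\}$, and would form an odd antihole with $q_1,\dots,q_k$. So $C=\emptyset$. If $e,e'$ exist, then $A\cup\{e\}$, $\emptyset$, $B\cup\{e'\}$ form a larger staircase in $\cG$, with banister $q_k\c q_1$. Its steps are $a\d b$, $e\d e'$ for nonadjacent $a,b$ in the first case, and $a\d e'$, $e\d b$ for adjacent $a,b$ in the second.\bbox

We now {\em anchor} certain stars. First anchor the ends of all long banisters. Then repeat the following for as long as possible: if two banisters are anticomplete to each other, and at least one of their left ends and at least one of their right ends is anchored, anchor all four ends.

A vertex is {\em heavy} for $R_0$ if it is major, or a left-star adjacent to $b_0$, or a right-star adjacent to $a_0$. Every heavy vertex is complete to $A$ or adjacent to $a_0$, and complete to $B$ or adjacent to $b_0$.

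\begin{thm}\label{heavy}
Let $Y$ be an anticonnected set of vertices heavy for $R_0$, not containing both an anchored left-star and an anchored right-star. Then
\begin{enumerate}
\item[(a)] $Y$ is complete to $A$ or to $a_0$; and
\item[(b)] if $Y$ contains a left-star then $Y$ is complete to $A$.
\end{enumerate}
\end{thm}
\Proof Let $Y$ be a minimal counterexample to these statements and their mirror images, and let $R_0$ be $a_0\d c_1\d c_2\c b_0$. Suppose first that (a) fails. Then $Y$ is an antipath $q_1\c q_k$, where $q_1$ is its only nonneighbour of $a_0$, and $q_k$ is its only vertex not complete to $A$. So $a_0\d Y\d a$ is an antipath for every $a\in A\sm C(Y)$.

\claim{1}{$k$ is odd.}

Suppose $k$ is even. Then every $Y$-complete vertex is adjacent to $a_0$ or complete to $A\sm C(Y)$. So $Y$ is complete neither to $b_0$ nor to $B$, and by minimality it has the same structure with left and right exchanged. Thus every $Y$-complete vertex is adjacent to $b_0$ or complete to $B\sm C(Y)$. In particular $R_0\cap C(Y)=\emptyset$. If a vertex of $A$ were $Y$-complete, its nonneighbours in $B$ would be too, contrary to \ref{three}(a). So $A$, and similarly $B$, is disjoint from $C(Y)$. Hence $q_k$ is a right-star, $q_1$ is a left-star, the other $q_i$ are complete to $A\cup B$, and $q_k$ is the only nonneighbour of $b_0$ in $Y$. If $k=2$, the banisters $a_0\d q_2$ and $q_1\d b_0$ are anticomplete, and so $q_1,q_2$ are anchored. If $k\ge4$, then $e=b_0$, $e'=a_0$ violate \ref{three}(c). Thus (1) holds.

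Take any step with $a_2$ nonadjacent to $q_k$, and let $Z$ be the hole $R_0\cup R_2$.

\claim{2}{$Z$ contains two $Y$-complete vertices.}

Let $Y'=Y\sm\{q_1\}$ and $Y''=Y\sm\{q_k\}$. As $k$ is odd, $Y'$-complete nonneighbours of $a_2$ and $Y''$-complete nonneighbours of $a_0$ are $Y$-complete. If $Y''$ is complete to $B$, then $b_2\in C(Y)$, and \ref{three}(a) applied to $Y''$ gives a second vertex in $R_0$. Otherwise, by minimality, $b_0$ is $Y''$-complete and hence $Y$-complete. By minimality again, $Y'$ contains no left-star, and \ref{three}(b) applied to $Y'$ gives a second vertex in $R_0^*$. Thus (2) holds.

Apply \ref{evenanti} to $Z$ and $a_0\d Y\d a_2$. Since $a_0,a_2$ are the only neighbours of $a_1$ in $Z$, it follows that $a_1\notin C(Y)$. As $S$ is step-connected, $q_k$ therefore has no neighbour in $A$, and is a right-star; so the argument applies to each rung of each step. The neighbour of $a_2$ in $R_2$ is adjacent to $q_k$, so it is $b_2$. If $c_1\in C(Y)$, then $q_1$ is the only nonneighbour in $Y$ of each vertex of $B$; but then $b\d Y\d a$ is an odd antihole for nonadjacent $a\in A$, $b\in B$. Otherwise $Y$ is complete to $B$ and to $c_2$, and $q_k$ is the only nonneighbour of $c_1$ in $Y$. Then the antipath $a_0\d Y$, with $e=c_1$ and $e'=c_2$, violates \ref{three}(c).

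So $Y$ satisfies (a) and its mirror image, and we may assume that (b) fails. Then $a_0,b_0\in C(Y)$, and $Y$ is an antipath $q_1\c q_k$ from a left-star to its only vertex not complete to $A$. A rung $R$ that starts at a nonneighbour of $q_k$ is disjoint from $C(Y)$, so $a_0\d R\d b_0$ is an odd gap. By \ref{parity}, $R_0^*\cap C(Y)=\emptyset$. By the mirror image of \ref{three}(b), $q_k$ is a right-star, and by minimality $q_2,\dots,q_{k-1}$ are complete to $A\cup B$. Apply \ref{RR} to $R_0$. The leap, or the interior of the antipath, has no common neighbour in $A\cup B$, since that would give an odd hole or antihole. So it contains $q_1$ and $q_k$, and equals $Y$. If $k=2$, then $Y\cup R_0^*$ is a long banister, and $q_1,q_2$ are anchored. Otherwise $R_0^*=\{c_1,c_2\}$, and these two vertices violate \ref{three}(c).\bbox

\begin{thm}\label{complete}
Every major vertex is complete to $A\cup B$.
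\end{thm}
\Proof Suppose that $x$ is major and not complete to $A$. Let $M$ consist of the major vertices, and the right-stars that are adjacent to all anchored left-stars. Let $X$ be the anticomponent of $M$ containing $x$; so $M\subseteq X\cup C(X)$. The vertices of $X$ are heavy for every long banister, and none is a left-star. By \ref{heavy}(a), the left ends of all long banisters are $X$-complete.

\claim{1}{$X$ is complete to $B$.}

Suppose not. By \ref{heavy}, $X$ contains no right-star, and the right ends of all long banisters are $X$-complete. Let $Z$ be the component containing $R_0^*$ of the set of vertices anticomplete to $S$. By \ref{path}, each $v\in N(Z)$ is major or a star. If it is a star, it is an end of a long banister through $Z$, or else it is heavy for $R_0$; in the latter case $X\cup\{v\}$ is not anticonnected, by \ref{heavy}(b). So $N(Z)\subseteq X\cup C(X)$, and $X\cup N(Z)$ is a skew cutset separating $Z$ from $S$. Thus (1) holds.

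\claim{2}{Every anchored left-star is $X$-complete.}

Let $c$ be the first to be anchored that is not. Then there is a banister $c\d d$, anticomplete to a banister whose left end $c'$ is $X$-complete. Take a shortest antipath $c\d w_1\c w_n$ with each $w_i\in X$ and with $w_n$ nonadjacent to some $a\in A$. For $b\in B$ nonadjacent to $a$, the antihole $b\d c\d w_1\c w_n\d a$ shows that $n$ is odd. So $d$ has a nonneighbour among the $w_i$, for otherwise $a\d d\d c'\d c\d w_1\c w_n$ is an odd antihole.

On the other hand, suppose $W=\{w_1,\dots,w_i\}$ is complete to some $a'\in A$, and let $b'\in B$ be nonadjacent to $a'$. By \ref{parity} with the vertex $c'$, the path $a'\d c\d d\d b'$ is not a $W$-gap, so $d\in C(W)$. Hence $w_n$ is a right-star, and is the only nonneighbour of $d$ among the $w_i$. Since $w_n\in M$ it is adjacent to $c$, so $n>1$. Now $e=d$ and $e'=c'$ violate \ref{three}(c). Thus (2) holds.

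Let $l$ be any left-star that is not $X$-complete. By (2) it is not anchored, so it starts no long banister.

\claim{3}{No anchored right-star is adjacent to $l$.}

Let $d$ be the first that is. If $d$ ends a long banister, then $X\cup\{l\}$ violates \ref{heavy}(b) for that banister. So $d$ is anticomplete to a banister $R$ with anchored ends, whose right end is nonadjacent to $l$. There is no edge from $l$ to $R^*$, since $l$ starts no long banister. Nor is $l$ adjacent to the left end of $R$, since $l\d R\d b\d d$ would be an odd hole for $b\in B$. So $l\d d$ is anticomplete to $R$, and $l$ is anchored, a contradiction. Thus (3) holds.

\claim{4}{Every right-star $r$ adjacent to $l$ is in $M$.}

Suppose $c$ is the first anchored left-star nonadjacent to $r$. Let $R$, from $c$ to $d$, be the banister through which $c$ was anchored, a long one if possible. By (3), $r$ is not anchored and $l$ is nonadjacent to $d$; and neither $l$ nor $r$ has a neighbour in $R^*$. So the only possible edges between $l\d r$ and $R$ are $lc$ and $rd$. If exactly one is present there is an odd hole, through a vertex of $A$ or $B$. If neither is, $l$ is anchored. So both are. If $R$ is long, we can add $l\d r$ to $S$ as a new rung, contrary to the choice of $S$. Otherwise $R$ is anticomplete to a banister whose left end $c'$ was anchored earlier, and $c'\d r\d d\d c\d a$ is a hole of length five for $a\in A$. Thus (4) holds.

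Let $Z$ be a component of $G\sm(X\cup C(X))$ that meets $A$. Since $X\cup N(Z)$ is not a skew cutset and $b_0\notin X$, we have $b_0\in Z\cup N(Z)$. So there is a path in $(Z\sm S)\cup\{b_0\}$ from a vertex with a neighbour in $A\cup C$ to $b_0$. It contains no major vertex, so by \ref{path} it contains a banister. The left end $l$ of this banister is in $Z$, so its right end $r$ is adjacent to $l$. By (4), $r\notin Z$. Hence $r=b_0$, contrary to (3).\bbox

\begin{thm}\label{nolong}
Neither $G$ nor $\cG$ contains a long prism.
\end{thm}
\Proof Here $S$ may have either parity. Let $N$ be the set of major vertices; by \ref{cross} and \ref{complete} it is complete to $A\cup B$. Let $Z$ be a component of what remains when $S$, $N$ and all stars are deleted. By \ref{path}, if $Z$ has an attachment in $B\cup C$ then no left-star is an attachment, and if it has one in $A\cup C$ then no right-star is. If $Z$ has attachments in $S$ and all are in $A$, then $A$, $N$ and the left-stars form a skew cutset; and similarly for $B$. So if $Z$ has an attachment in $S$, it is anticomplete to all stars. Let $I$ be the union of these components.

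If $N=\emptyset$, then $S\cup I$ is one side of a 2-join. If $N$ and $C\cup I$ are both nonempty, then $A\cup B\cup N$ is a skew cutset separating $C\cup I$ from $R_0$. If $C\cup I=\emptyset$, then $A,B$ is a homogeneous pair. Each is a contradiction.\bbox

\section{Short prisms}

From now on every rung of every prism has length one. Two configurations built from such prisms still have to be excluded.

\begin{thm}\label{knot}
There is no appearance of $K_4$ in $G$.
\end{thm}
\Proof By \ref{lines} and \ref{nolong}, such an appearance $K$ has eight vertices. Its four rungs of length zero form a hole, with nonadjacent pairs $T_1,T_2$; and its other two rungs $P_1,P_2$ are edges, each of which joins each pair $T_j$ by a path of length three. In $\cG$ it has the same structure, with the $P_i$ and $T_j$ exchanged. Let $M=C(T_1)\cup C(T_2)$. This set includes $T_1\cup T_2$. It also contains every major vertex, since a vertex outside $M$ is anticomplete to some edge of the hole $T_1\cup T_2$, and that edge is in a triangle of $K$.

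We claim that $M$ separates $P_1$ from $P_2$. If not, choose $P_1,P_2$ (keeping $T_1,T_2$ fixed) and a path between them in $G\sm M$, as short as possible. By \ref{attach} and \ref{lines}, part of its interior replaces a rung. A rung of length zero could be replaced only by a vertex of $M$, or by a longer rung, contrary to \ref{lines}. So $P_1$ or $P_2$ is replaced, and we obtain a shorter path. This establishes the claim.

By the claim in $\cG$, every antipath from $T_1$ to $T_2$ has a vertex that is anticomplete to $P_1$ or to $P_2$. No vertex of $M$ is like this, since it would lie in a hole of length five. So $M$ is not anticonnected, and is a skew cutset, a contradiction.\bbox

A {\em cube} consists of disjoint nonempty sets $A,B,C,D$, where $A$ is complete to $C$ and anticomplete to $D$, $B$ is complete to $D$ and anticomplete to $C$, and the following hold. For every partition of $A$ or $B$ into two nonempty sets, both are met by a {\em square}, that is, a step consisting of two edges $a_1b_1,a_2b_2$ between $A$ and $B$. For every such partition of $C$ or $D$, both sets are met by an {\em antisquare}, that is, two anticomplete edges $c_1d_1,c_2d_2$ between $C$ and $D$. Each of the four sets has at least two vertices. If each has exactly two, the cube is a {\em double diamond}. Note that $C,D,B,A$ is a cube in $\cG$.

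\begin{thm}\label{cube}
$G$ contains no double diamond.
\end{thm}
\Proof Suppose it does, and take a cube with maximal union $K$. Call a vertex outside $K$ {\em minor} if its neighbours in $K$ lie in one of $A\cup B$, $C\cup D$, $A\cup C$, $B\cup D$, and {\em major} if they include one of $A\cup B$, $C\cup D$, $A\cup D$, $B\cup C$. Complementation exchanges these notions. No vertex is both, since it would lie in a hole of length five.

\claim{1}{Every vertex $v\notin K$ is minor or major.}

Suppose not. By symmetry and complementation, we may assume that $v$ has neighbours in $A$ and $D$, and nonneighbours in $B$ and $D$. Take an antisquare with $v$ adjacent to $d_1$ and not to $d_2$, and a nonneighbour $b\in B$. Since $v\d c_2\d d_2\d b\d d_1$ is not a hole, $v$ is nonadjacent to $c_2$. Hence any neighbours $a\in A$ and $b'\in B$ of $v$ are adjacent, as otherwise $v\d a\d c_2\d d_2\d b'$ is a hole. If $v$ is complete to $A$, it is therefore anticomplete to $B$, and can be added to $C$. Otherwise take a square with $v$ adjacent to $a_1$ and not to $a_2$; then $v\d a_1\d a_2\d b_2\d d_1$ is an odd hole. Thus (1) holds.

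\claim{2}{The attachments in $K$ of a connected set $F$ of minor vertices lie in one of $A\cup B$, $C\cup D$, $A\cup C$, $B\cup D$.}

If not, we may assume $F$ is a path $f_1\c f_k$ with $k\ge2$, where $f_1$ alone has neighbours in $A$, and $f_k$ alone has neighbours in $D$. Any square forms a prism with any edge $cd$ between $C$ and $D$. In such a prism, no minor vertex is major (it would lie in a hole $v\d a_1\d c\d d\d b_2$). Outcome (c) of \ref{prism} is excluded by \ref{knot}, and outcome (b) would require a single vertex that is not minor. So only (a) occurs, with $n=2$.

Call an edge between $A$ and $B$, or between $C$ and $D$, {\em matched} if $f_1$ is adjacent to just its end in $A\cup C$, and $f_2$ to just its other end. Call it {\em missed} if it is anticomplete to $\{f_1,f_2\}$. Apply \ref{prism} to $F$ and a prism containing a neighbour $a_1\in A$ of $f_1$ and a neighbour $d\in D$ of $f_k$. The path obtained has an attachment in $A$, so it is $f_1\d f_2$, and $a_1b_1$ is matched. Applying \ref{prism} to $\{f_1,f_2\}$, we see that in a prism with a matched rung every rung is matched or missed. So each edge between $C$ and $D$ is matched or missed. Not all are matched, since then $f_1,f_2$ could be added to $A,B$.

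If $f_1$ is complete to $A$, then the edges of all squares are matched, and $f_1,f_2$ can be added to $C,D$. So we may choose the square above with $a_2b_2$ missed, and then $cd$ is matched. Hence there is an antisquare with $c_1d_1$ matched and $c_2d_2$ missed, and $a_1\d f_1\d f_2\d d_1\d b_2\d d_2\d c_2$ is an odd hole. Thus (2) holds.

Consider the components of the set of minor vertices, and the anticomponents of the set $Y$ of major vertices. No anticomponent is complete to $A\cup D$, since by (2) $A\cup D\cup Y$ would be a skew cutset; and likewise for $B\cup C$. Using this and (2) in both $G$ and $\cG$, we find that every component attaches within $A\cup B$ or $C\cup D$, and every anticomponent is complete to $A\cup B$ or $C\cup D$.

Suppose some component attaches within $A\cup B$. As $A\cup B\cup Y$ is not a skew cutset, no anticomponent is complete to $A\cup B$. As $C,D$ is not a homogeneous pair, some component attaches within $C\cup D$; so no anticomponent is complete to $C\cup D$ either. Hence $Y=\emptyset$, and $G$ has a 2-join, a contradiction. The same argument applies with $A\cup B$ and $C\cup D$ exchanged. So there are no minor vertices, and by complementation no major ones. But then $A,B$ is a homogeneous pair.\bbox

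We can now sharpen the results of section 2.

\begin{thm}\label{sharp}
Let $X$ be anticonnected.
\begin{enumerate}
\item[(a)] Every odd $X$-gap has length three, and no hole disjoint from $X$ contains one.
\item[(b)] Every even antipath with interior in $X$, between consecutive internal vertices of an $X$-gap, has length two.
\item[(c)] There are no anticomplete $X$-edges $pp',qq'$ and adjacent vertices $f,f'\notin C(X)$ such that the edges from $\{f,f'\}$ to $\{p,p',q,q'\}$ are exactly $fp,fq,f'p',f'q'$.
\end{enumerate}
\end{thm}
\Proof An odd gap of length at least five forms a long prism with its leap. If a hole contains an odd gap, then by \ref{parity} it is the union of two; so it is $p_1\c p_6$, with $p_1,p_4$ its only $X$-complete vertices. Take a shortest antipath with interior in $X$ joining $p_2,p_3$ or $p_5,p_6$; say it is $p_2\d q_1\c q_m\d p_3$. It forms an antihole with $p_1,p_4$, so $m$ is even. Hence $p_5,p_6$ both have nonneighbours among the $q_i$. By minimality each has exactly one, these being $q_1$ and $q_m$. If $m=2$, the eight vertices form a double diamond or an appearance of $K_4$. If $m\ge4$, then $p_2,p_3,p_5,p_6$ and the $q_i$ form a long prism in $\cG$. So (a) holds.

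Statement (b) follows from \ref{evenanti} and \ref{nolong}. In (c), the gap $p\d f\d f'\d q'$ yields an odd antipath from $f$ to $f'$ through $X$, and it forms a long prism in $\cG$ with $p,p',q,q'$.\bbox

\section{Odd wheels}

The following lemma is the main tool in the rest of the proof.

\begin{thm}\label{cap}
Let $X$ be anticonnected, and let $Z$ be a hole capped by $X$ at $uu'$. Let $U$ be a connected set that is anticomplete to $\{u,u'\}$ and meets $C(X)$, such that $U\cup Z$ is connected. Then $Z$ has length four, and some $X$-complete vertex of $U$ has a neighbour in $Z$.
\end{thm}
\Proof Take a path $w_1\c w_k$ in $U\sm Z$ such that $w_1$ alone has neighbours in $Z$, and $w_k$ alone is $X$-complete. We must show that $|Z|=4$ and $k=1$. Write $Z$ as $u\d x\c x'\d u'$, and let $h,h'$ be the first and last neighbours of $w_1$ in this order. Consider the gaps $u\c h\d w_1\c w_k$ and $u'\c h'\d w_1\c w_k$. If the first is odd, then $h=x'$ by \ref{parity} applied to $u'$; and it has length three, so $|Z|=4$ and $k=1$. Thus we may assume both are even. Then $h\c h'$ is odd, so $Z$ has an odd number of $\{w_1\}$-edges. By \ref{parity}, $h,h'$ are adjacent, and are the only neighbours of $w_1$ in $Z$.

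Suppose $|Z|\ge6$, and apply \ref{hat}. If $y\in X$ has no neighbour in $Z\sm\{u,u'\}$, there is a long prism with triangles $\{y,u,u'\}$ and $\{w_1,h,h'\}$. So $X$ contains $y,y'$ such that $y\d x\c x'\d y'$ is an odd path. As $w_k$ is adjacent to both its ends, it has a neighbour in the interior, and so $k=1$. Then $x\c h$ is even, and since $w_1\d y\d x\c h$ is not an odd hole, $h=x$. Similarly $h'=x'$, contradicting $|Z|\ge6$.

So $|Z|=4$, $h=x$, $h'=x'$ and $k$ is odd. Suppose $k\ge3$. An antipath from $x$ to $w_1$ through $X$ is even, because of $u'$; so by \ref{sharp}(b), some $y\in X$ is nonadjacent to both. Let $w_j$ be its first neighbour. If $y$ is adjacent to $x'$, then the hole $y\d u\d x\d w_1\c w_j$ has three neighbours of $x'$ and only one $\{x'\}$-edge, contrary to \ref{parity}. If not, there is a long prism with triangles $\{y,u,u'\}$ and $\{w_1,x,x'\}$.\bbox

Let $X$ be anticonnected, and let $Z$ be a hole disjoint from $X$ and not included in $C(X)$. The components of $Z\cap C(X)$ are its {\em segments}. We call $(Z,X)$ an {\em odd wheel} if $Z$ has a segment of odd length and is not capped by $X$. By \ref{parity} it then has at least two odd segments, and so $|Z|\ge6$.

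\begin{thm}\label{wheel}
$G$ has no odd wheel.
\end{thm}
\Proof Suppose $(Z,X)$ is one, with $|X|$ maximum, and then with $|Z\cap C(X)|$ minimum. Let $D=V(G)\sm(X\cup C(X))$. Colour $Z$ with $0$ and $1$ so that the colour changes exactly across $X$-edges. Below, $F$ is a connected subset of $D\sm Z$, and ``attachment'' means attachment in $Z$.

\claim{1}{Let $M$ be a subpath of $Z$ of length two or three whose $X$-edges are exactly two consecutive edges. No $F$ has all its attachments in $M$, including both ends of $M$.}

Otherwise replace $M$ by a path through $F$. One segment loses two edges, and may split; the others keep their edges. This gives an odd wheel with fewer $X$-complete vertices, so (1) holds.

\claim{2}{If $p,q$ are nonadjacent attachments of $F$ with different colours, then each path of $Z$ between them has an attachment in its interior.}

Suppose that one of the paths, $M$, does not. With a path through $F$ it forms a hole with an odd number of $X$-edges, which is therefore capped at an edge $uu'$ of $M$. We may assume $q\notin\{u,u'\}$. Walk along $Z$ from $q$, away from $M$, to the first $X$-complete vertex $z$. It is not in the segment of $uu'$. By \ref{cap}, the hole is $v\d u\d u'\d q$ for some $v\in F$, and $z$ is adjacent to $v$ or $q$. Let $X'=X\cup\{v\}$, which is anticonnected.

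If $z$ is adjacent to both, then $u\d u'\d q\d z$ is an $X'$-gap, contrary to \ref{sharp}(a). So $\{v,q\}$ is the interior of an odd $X$-gap, and every $X$-complete vertex is adjacent to $v$ or $q$. Suppose some $X$-edge of $Z$ other than $uu'$ is not an $X'$-edge. Then it is $zz'$, where $z$ is adjacent to $q$, and $z'$ to $v$; and $uu'$, $z'z$ violate \ref{sharp}(c). So $Z$ has an odd number of $X'$-edges, and at least three $X'$-complete vertices, contrary to \ref{parity}. Thus (2) holds.

Call $F$ {\em bad} if it has nonadjacent attachments of different colours. By \ref{rest}, $D$ is connected. It meets $Z$ in both colours, namely next to the two ends of an odd segment, so there is a bad set. By (1), if $F$ is not bad then its attachments have one colour, or are the two ends of an $X$-edge. By (2), if $F$ is bad then at least two $X$-edges of $Z$ have both ends attachments.

\claim{3}{No single vertex $v$ is bad.}

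Otherwise $Z$ has at least two $(X\cup\{v\})$-edges, and by the choice of $X$ all its segments with respect to $X\cup\{v\}$ are even. So an odd $X$-segment has an odd number of edges that are not $\{v\}$-edges. Hence an odd number of its edges lie in some subpath $M$ of $Z$, of length at least two, between consecutive neighbours of $v$. By (2), $M$ has an even number of $X$-edges. So $M\cup\{v\}$ gives an odd wheel with fewer $X$-complete vertices. Thus (3) holds.

A minimal bad set $F$ is therefore a path $f_1\c f_k$ with $k\ge2$. Let $X_1,X_2$ be the attachments of $F\sm\{f_k\}$ and $F\sm\{f_1\}$. If both are $X$-edges, they are disjoint by (1), and $Z\cup F$ is a long prism. So we may assume that $X_2$ has colour $1$, and attachments of colour $0$ are adjacent only to $f_1$. Either $X_1$ has colour $0$, or it is an $X$-edge. In both cases there is an $X$-edge $pp'$ of $Z$, with $p$ of colour $0$, such that $p\d F\d p'$ is a hole. It is capped at $pp'$. Let $s\d p\d p'\d s'$ be a subpath of $Z$, and let $U=Z\sm\{s,p,p',s'\}$. Then $U$ contains an $X$-edge $qq'$, where $q$ has colour $0$ say; and $X_1\cap X_2\subseteq\{s\}$.

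Suppose $F$ has an attachment in $U$. By \ref{cap}, $k=2$, and some $X$-complete vertex of $U$ is adjacent to exactly one of $f_1,f_2$. So $F$ is the interior of an odd gap, and $q,q'$ are attachments. Then $p,q\in X_1$, so $X_1$ has colour $0$, and $pp',qq'$ violate \ref{sharp}(c).

So all attachments are in $\{s,p,p',s'\}$, and they include the ends of a second $X$-edge. By (1), all four are attachments and $X$-complete. Then $p,s'\in X_1$, so $X_1$ has colour $0$, and the neighbours of $f_k$ in $Z$ are exactly $s$ and $p'$. This contradicts (1).\bbox

\begin{thm}\label{edge}
Let $X$ be anticonnected, and let $x\d u\d u'\d x'$ be a path with $u,u'\in C(X)$. Let $U$ be connected and anticomplete to $\{u,u'\}$, and contain a neighbour of every vertex of $X\cup\{x,x'\}$. Then $x$ or $x'$ is $X$-complete.
\end{thm}
\Proof Suppose not. A path from $x$ to $x'$ through $U$ completes a hole $Z$ of length at least six, and by \ref{wheel} it is capped at $uu'$. By \ref{cap}, it is not capped by a single vertex of $X$. So by \ref{hat} there are $y,y'\in X$ such that $y\d x\c x'\d y'$ is a path. Take a minimal path $P$ in $U\sm Z$ from a vertex with a neighbour in $Z\cap U$ to a neighbour $w$ of $y$ or $y'$. By \ref{cap} applied to $\{y,y'\}$, we may assume $w$ is adjacent to $y$ and not to $y'$. Then there is a path from $y$ to $x'$ with interior in $P\cup(Z\cap U)$. It forms a hole with $u'$, and another with $y'$ and $u$, and one of these is odd.\bbox

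\section{The even pair}

This completes the proof of \ref{steps}, and hence of \ref{main}.

\begin{thm}\label{end}
$G$ has an even pair.
\end{thm}
\Proof Since $G$ is connected and not complete, there is a maximal nonempty anticonnected set $T$ such that $Y=C(T)$ is not a clique. Let $D=V(G)\sm(T\cup Y)$; ``gap'' will mean $T$-gap. By the maximality of $T$:

\claim{1}{The neighbours in $Y$ of each vertex of $D$ form a clique.}

By \ref{rest}, $D$ is connected, and any two nonadjacent vertices of $Y$ are joined by a gap. By (1), every gap has length at least three. Applying \ref{edge} in $\cG$, with $F$ as the anticonnected set and $U=T$, gives:

\claim{2}{If $a\d x\d y\d b$ is a gap, and $F\subseteq D$ is connected and anticomplete to $\{a,b\}$, then $x$ or $y$ is anticomplete to $F$.}

Our first task is to exclude gaps of length three.

\claim{3}{If there is a gap of length three, then there are gaps $a\d c_1\c c_n\d b$ and $a\d x\d y\d b$, with $n\ge3$ odd, such that $y$ is adjacent to $c_n$ and to none of $c_2,\dots,c_{n-1}$, and $x$ is nonadjacent to $c_n$.}

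Let $a'\d x\d y\d b'$ be a gap. Every vertex of $Y$ is adjacent to $x$ or $y$, and so is equal or adjacent to $a'$ or $b'$. By \ref{flat} some vertex is anticomplete to $\{a',b'\}$. Let $F$ be a component of the set of such vertices; then $F\subseteq D$. As $D$ is connected, $N(F)$ contains some $y'\in D$, say adjacent to $b'$ and not to $a'$. As there is no star cutset, it also contains some $x'$ nonadjacent to $b'$, and hence adjacent to $a'$. If $x'\in D$, it is nonadjacent to $y'$ by (2), and there is a gap $a'\d x'\c y'\d b'$ through $F$. If $x'\in Y$, there is a gap $x'\c y'\d b'$ through $F$, and it is even by \ref{parity} applied to $a'$. Either way we have a gap $a\d c_1\c c_n\d b$ of length at least four, and $n$ is odd by \ref{sharp}(a). By (1) we may assume $a\d x\d y\d b$ is a gap.

Let $W=\{c_2,\dots,c_{n-1}\}$. By (2) we may assume $y$ is anticomplete to $W$. If $x$ is adjacent to $c_n$, it is anticomplete to $W$ by (2), and adjacent to $c_1$ since there is no odd hole. Then (3) holds for the reversed gap, with $c_n,x$ in place of $x,y$. So we may assume that neither $x$ nor $y$ is adjacent to $c_n$. Then $y$ is nonadjacent to $c_1$, since there is no odd hole. Put $c_0=a$, and let $c_i$ be the last neighbour of $x$. The hole $x\d c_i\c c_n\d b\d y$ shows that $i$ is odd. If $i\ge3$, then $a\d x\d c_i\c c_n\d b$ is an odd gap of length at least five. So $i=1$, and the conclusion holds with both gaps reversed. Thus (3) holds.

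\claim{4}{Every gap is even.}

Otherwise take the gaps of (3), and let $U=\{a,x,c_1,\dots,c_{n-2}\}$, which is connected and anticomplete to $\{b,c_n\}$. Since $a$ is nonadjacent to $y,c_{n-1},c_n$, all antipaths through $T$ from $c_n$ to $y$ or to $c_{n-1}$ are even. By \ref{sharp}(b), those to $c_{n-1}$ have length two; so some $t\in T$ is nonadjacent to $c_{n-1}$ and $c_n$. Let $y\d s_1\c s_j\d c_n$ be a shortest antipath with interior in $T$; then $j$ is odd.

Suppose $j=1$. A path from $y$ to $c_{n-1}$ through $U$ forms a hole with $c_n$, capped by $\{b\}$ at $yc_n$. By \ref{cap} with the connected set $\{a,s_1\}$, this hole is $y\d c_n\d c_{n-1}\d z$, where $z\in\{x,c_1\}$. As there is no hole of length five, $z$ is adjacent to $s_1$ and not to $t$. Now the hole $t\d a\d z\d c_{n-1}\d c_n\d b$ contains the odd $\{y,s_1\}$-gap $z\d c_{n-1}\d c_n\d b$, contrary to \ref{sharp}(a).

So $j\ge3$, and $t$ is adjacent to $y$. By \ref{edge}, applied to $U$ and the anticonnected set $\{y,s_1,\dots,s_{j-1}\}$, the sequence $s_j\d b\d c_n\d c_{n-1}$ is not a path. So $c_{n-1}$ is adjacent to $s_j$. It is then adjacent to every $s_i$, since antipaths from $c_n$ to $c_{n-1}$ through $T$ have length two. In $\cG$, the hole $a\d y\d s_1\c s_j\d c_n$ is capped by $\{c_{n-1}\}$ at $ay$, and the connected set $\{t\}$ contradicts \ref{cap}. Thus (4) holds.

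Let $P=a\d c_1\c c_n\d b$ be a shortest gap; so $n\ge3$ is odd. Let $A$ and $B$ be the sets of vertices of $Y$ whose only neighbour in $P^*$ is $c_1$ and $c_n$ respectively. Let $Y_1$ be the set of other vertices of $Y$ with a neighbour in $P^*$. By (1), $A$ and $B$ are cliques, and they are anticomplete since there is no odd hole. By the choice of $P$, the set $Y_1$ is complete to $A\cup B$.

\claim{5}{$A=\{a\}$ and $B=\{b\}$.}

Let $U$ be the component of $G\sm(A\cup N(A))$ that includes $B\cup\{c_2,\dots,c_n\}$. Suppose there are $x,x'\in N(U)$ and $u,u'\in A$ such that $xu,x'u'$ are edges and $xu',x'u$ are not. Then $x,x'\notin T\cup Y_1\cup\{c_1\}$, so neither is complete to the anticonnected set $T\cup\{c_1\}$. By \ref{edge} applied to this set, $x$ and $x'$ are adjacent. By (1), they are both in $D$ or both in $Y$. If both are in $D$, then \ref{cap} applied to $T$ gives a vertex of $U\cap Y$ adjacent to one of them, contrary to (1). If both are in $Y$, then \ref{cap} applied to $\{c_1\}$ gives $z\in U$ adjacent to $c_1$ and, say, to $x$. Then $z\in D$, and $x\d z\d c_1\d u'$ is an odd gap, contrary to (4).

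So the neighbour sets in $A$ of the vertices of $N(U)$ are nonempty and nested, and some $u\in A$ is complete to $N(U)$. As $N(U)\cup\{u\}$ is not a star cutset, $|A|=1$. Similarly $|B|=1$, and (5) holds.

Suppose that $R$ is an odd path from $a$ to $b$. It avoids $T\cup Y_1$, so by (5) the vertices of $R^*\cap Y$ are anticomplete to $P^*$. Since $R\cup P^*$ is not an odd hole, $R\not\subseteq Y$. By (4), some component $\sigma$ of $R\cap Y$ is an odd path, and we may assume $b\notin\sigma$. Let $x'$ be the vertex after $\sigma$ on $R$. Let $x$ be the vertex before it, or $c_1$ if $a\in\sigma$. Then $x,x'\in D$, and
\[U=(R\cup P^*)\sm(\sigma\cup\{x,x'\})\]
is connected, is anticomplete to $\sigma$, contains $b$, and contains neighbours of $x$ and $x'$. So $x\d\sigma\d x'$ is part of a hole whose other vertices, if any, are in $U$. By \ref{wheel} this hole is capped by $T$ at $\sigma$. By \ref{cap}, some vertex of $U\cap Y$ is adjacent to $x$ or $x'$, contrary to (1). Hence $a,b$ is an even pair.\bbox

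\section{Acknowledgements}

The debt to Chudnovsky, Robertson, Seymour and Thomas~\cite{CRST} is large. The order in which subgraphs are excluded is theirs, as are balanced pairs, appearances, strip systems, staircases, cubes and odd wheels. The statements \ref{parity}--\ref{evenanti}, \ref{balanced}, \ref{attach}, \ref{evenprism}--\ref{saturate}, \ref{prism}, \ref{evenmajor}, \ref{path} and \ref{cube}--\ref{edge} are versions of results in their paper. They are all proved again here, in several cases by essentially their arguments.

Section 10 reworks the approach of Maffray and Trotignon~\cite{MT} and of Chudnovsky and Seymour~\cite{CS}; the set $T$, the shortest gap and the cliques $A,B$ come from there. So does the idea of treating an edge in no triangle as a defect: in the complement it is a ``dominant pair'' of \cite{CS}. Deleting an edge that lies in no maximum clique is a standard device for minimal imperfect graphs. Trotignon~\cite{Trot} studied the relation between unbalanced skew partitions and 2-joins, starting from the decomposition theorem. We have not found elsewhere the direct proof of \ref{skew}, the anchoring argument of section 7, the proof of \ref{knot}, or the derivation of \ref{wheel} from \ref{cap}.

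\end{document}
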